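\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\C}{{\bf C}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\B}{{\bf B}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\begin{document}
\begin{center}
{\Large \bf The optimal growth of the volume per cusp}\\
{\Large \bf of complex hyperbolic manifolds}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip
\begin{abstract}
We prove that an $n$-dimensional complex hyperbolic manifold with $k$
cusps has volume at least $(cn)^n k$, where $c>0$ is an explicit
absolute constant, and that this is best possible apart from the value
of $c$. Neither arithmeticity nor any condition on the cusps is
assumed. The best earlier bound in high dimensions was $2^nk/n$, under
a condition on the cusps. The proof uses the integrality of complex
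hyperbolic lattices to show that cusps are sparse.
\end{abstract}

\bigskip
{\bf MSC Numbers:} 32Q45, 22E40, 14D07

\section{Introduction}

Let $X$ be a complex hyperbolic manifold of dimension $n\geq 2$ with
$k\geq 1$ cusps and finite volume $\Vol(X)$, the holomorphic sectional
curvature being $-1$. How small can $\Vol(X)/k$ be? After the work of
Hersonsky and Paulin [11], Parker [17] proved the lower bound
$2^{n-1}/(n(6\pi)^{2n^2-3n+1})$. Hwang [12] introduced algebraic
geometry into the problem and obtained
$$\frac{\Vol(X)}{k}\geq \frac{(4\pi)^n}{n!\,D}\Big(1-\frac{n+1}{D}\Big),
\qquad D=\binom{5n+4}{n}-\binom{3n+2}{n},$$
which is of size $n^{-n}e^{O(n)}$. His proof uses a smooth
compactification by abelian varieties, which is available when all
parabolic elements of $\pi_1(X)$ are unipotent. More generally, $X$ is
called {\it torsion-free at infinity} if its toroidal compactification
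has no orbifold points. For $n\geq 6$, the strongest result we know of
is the following one of Bakker and Tsimerman, which extends a bound of
Parker for unipotent cusps.

\medskip
{\bf Theorem 1 [2]} {\it If $X$ is torsion-free at infinity, then
$\Vol(X)/k\geq 2^n/n$.}

\medskip
We will determine the true order of growth. Put
$$b(n):=\max\Big\{\Big(\frac{n}{1500}\Big)^n,\ \frac{4^{n-1}}{n^2\log n}\Big\}.$$

\medskip
{\bf Theorem 2} {\it Every complex hyperbolic manifold $X$ of finite
volume and dimension $n\geq2$ with $k\geq1$ cusps satisfies
$$\frac{\Vol(X)}{k}\ \geq\ \frac{b(n)}{400^n}\ \geq\ \Big(\frac{n}{10^6}\Big)^n.$$
If $X$ is torsion-free at infinity, then $\Vol(X)/k\geq b(n)$.}

\medskip
{\bf Theorem 3} {\it For every $n\geq 2$ there is such a manifold, with
unipotent cusps, for which $\Vol(X)/k\leq(135\,n)^n$.}

\medskip
Thus, with or without a condition on the cusps,
$$\inf_{\dim X=n}\frac{\Vol(X)}{k}=\exp\big(n\log n+O(n)\big).$$
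The first term in $b(n)$ is the main point. The second is elementary,
and makes Theorem 2 stronger than Theorem 1 for every $n\geq 6$. We do
not determine the best constant in the term $O(n)$. For $n\leq 5$ we do
not improve the bounds of [2], [7] and [8], of which the one for $n=2$
is sharp.

\medskip
The number $2^n/n$ is a lower bound for the volume of each member of a
family of disjoint cusp neighborhoods. We enlarge these neighborhoods
by a distance of about $\log n$, and show that no point is then covered
more than $e^{2n}$ times. The reason is arithmetic, even when $X$ is
not. As shown in [1] and [3] using [9], the group $\pi_1(X)$ is defined
over a ring of algebraic integers. This forces the entrywise powers of
the Gram matrix of the cusps near a point to have small rank, whatever
the degree of the number field, whereas too many cusps would make these
ranks large. Rotations at the cusps are handled by a separate argument
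with theta functions.

\medskip
Several ideas are borrowed. Bounding Galois conjugates by the Schwarz
lemma comes from the theory of modular embeddings; see [22] and [13].
Short vectors of integral lattices over $\Z$ were counted by a
polynomial method in [18]. The inequality between rank and trace used
in Lemma 3 is that of Welch [25], and Lemma 5 follows Blichfeldt's
method for sphere packings [4].

\section{Results on cusps, rigidity and Hodge theory}

This section fixes the notation and collects the known results to be
used. Put $N=n+1$ and give $\C^N$ the form
$\la y,y'\ra=-y_0\bar y'_0+y_1\bar y_1'+\cdots+y_n\bar y'_n$. Points of
the ball $\B$ are represented by vectors $x$ with $\la x,x\ra=-1$, and
$\cosh(d(x,x')/2)=|\la x,x'\ra|$. Write $X=\B/\Gamma$ with
$\Gamma\subset{\rm PU}(n,1)$ torsion-free, and let $\tilde\Gamma$ be the
preimage of $\Gamma$ in ${\rm SU}(n,1)$.

For each parabolic fixed point of $\Gamma$, choose a null vector $v$
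representing it, scaled so that the group of vertical translations in
$\Gamma$ at this point is generated by
$$T_v=1+R_v,\qquad R_v\,y=\sqrt{-1}\,\la y,v\ra v.$$
Let ${\cal C}$ be the set of the chosen vectors, and put
$t_v(x):=2|\la v,x\ra|^2$. Then for $m\geq1$,
\begin{equation}
2\sinh\big(d(x,T_v^mx)/2\big)=m\,t_v(x).
\end{equation}

We recall the structure of a cusp from [2, Section 2] and [15]. There
are coordinates $(\zeta,z)\in\C^{n-1}\times\C$ in which $\B$ is given by
$u:={\rm Im}\,z-|\zeta|^2>0$ and the vertical translations in $\Gamma$
are generated by $z\mapsto z+1$. In them $t_v=1/u$, and the volume
element is $4^{n-1}u^{-n-1}$ times the Euclidean one. The Heisenberg
translations form a normal subgroup of the stabilizer $\Gamma_v$, with
finite quotient $G_v$. Their horizontal parts form a lattice
$\Lambda_v\subset\C^{n-1}$, on which $G_v$ acts faithfully. The function
$q=e^{2\pi\sqrt{-1}z}$ is the fiber coordinate of the dual of an ample
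line bundle $L_v$ on $A_v=\C^{n-1}/\Lambda_v$. Up to sign, $c_1(L_v)$ is
the commutator form $\Lambda_v\times\Lambda_v\to T_v^{\Z}\cong\Z$, whose
Pfaffian is
$$d_v:=h^0(A_v,L_v)=4^{n-1}\,{\rm covol}(\Lambda_v).$$
The group $G_v$ acts on $(A_v,L_v)$, freely outside the zero section
because $\Gamma$ is torsion-free. Hence {\it the stabilizer in $G_v$ of
any point of $A_v$ is cyclic}. Define
$$\delta:=\sum\frac{d_v}{|G_v|},$$
with one term for each of the $k$ cusps. The manifold $X$ is
torsion-free at infinity when each $G_v$ acts freely on $A_v$. In that
case $d_v/|G_v|$ is the Euler characteristic of a line bundle on
$A_v/G_v$, so that $\delta\geq k$.

By the above, $\{t_v\leq t\}/\Gamma_v$ has volume $t^nd_v/(n|G_v|)$.
Unfolding gives the first part of the next statement.

\medskip
{\bf Proposition 1 (cf. [2], [17])} {\it For every measurable
$f\geq0$,
$$\int_X\sum_{v\in{\cal C}}f(t_v(x))\,dx=\delta\int_0^\infty f(t)\,t^{n-1}dt.$$
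Moreover, $|\la v,v'\ra|\geq2$ for distinct $v,v'\in{\cal C}$.}

\medskip
For the second part, note that $T_vT_{v'}$ has trace
$2-|\la v,v'\ra|^2$ on the span of $v,v'$ and is the identity on its
orthogonal complement. It would be elliptic if $|\la v,v'\ra|<2$.

Given $x\in\B$ and distinct $v_1,\ldots,v_M\in{\cal C}$, we will write
$t_i=t_{v_i}(x)$ and take coordinates with $x=(1,0,\ldots,0)$. Then
$v_i=a_i(1,\xi_i)$ with $2|a_i|^2=t_i$ and $\xi_i$ a unit vector of
$\C^n$. If $z_{ij}$ is the Hermitian product of $\xi_i$ and $\xi_j$, then
\begin{equation}
\la v_i,v_j\ra=a_i\bar a_j(z_{ij}-1),\qquad
|1-z_{ij}|\geq\frac{4}{\sqrt{t_it_j}}\quad(i\neq j).
\end{equation}
In particular the number
$$M(t):=\max_{x\in\B}\ \#\{v\in{\cal C}: t_v(x)\leq t\}$$
is finite, and $M(t)\leq1$ for $t<2$.

\medskip
Fix a neat subgroup $\Gamma'\subset\tilde\Gamma$ of finite index. Then
$\B/\Gamma'$ is a smooth quasi-projective variety with unipotent cusps
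[15]. The representation of $\Gamma'$ on $\C^N$ is irreducible, and
$H^1(\Gamma',\mathfrak{sl}_N(\C))=0$ by [10]. The same holds for its
conjugates under ${\rm Aut}(\C)$. So the theorems of Esnault--Groechenig
[9, Theorem 1.1] and of Simpson and Mochizuki [24], [14, Chapter 10]
apply, as explained in [1, Section 7] and [3, Section 4].

\medskip
{\bf Proposition 2 [9], [14]} {\it In a suitable basis of $\C^N$, all
elements of $\tilde\Gamma$ have entries in the ring of integers
${\cal O}_K$ of a number field $K$. For each $\sigma\in{\rm Aut}(\C)$,
the representation $\gamma\mapsto\sigma(\gamma)$ of $\Gamma'$ is the
monodromy of a polarized complex variation of Hodge structure on
$\B/\Gamma'$.}

\medskip
Strictly speaking, [9] gives the first assertion for $\Gamma'$. It
follows that all traces on $\tilde\Gamma$ are algebraic, and so are all
entries, since $\Gamma'$ spans the matrix algebra. After enlarging $K$,
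the sum of the finitely many $\tilde\Gamma$-translates of ${\cal O}_K^N$
is a free invariant lattice.

Finally, we need the following case of Schmid's theorems on
degenerations. For complex variations see also [20] and [6].

\medskip
{\bf Proposition 3 [21]} {\it Let $F^\bullet(\zeta,z)$ be the Hodge
filtration on $\C^N$ of a polarized variation on $\B$, with
$F^\bullet(\zeta,z+1)=e^RF^\bullet(\zeta,z)$, where $R^2=0$ and $e^R$
preserves the polarization. Then $e^{-zR}F^\bullet(\zeta,z)$ extends
holomorphically over $q=0$. Its value $F^\bullet_\zeta$ at $q=0$ and the
weight filtration $\im R\subset\ker R\subset\C^N$ form a mixed Hodge
structure, in which $R$ has type $(-1,-1)$. The three graded pieces are
polarized variations of Hodge structure in the variable $\zeta$.}

\section{Proof of Theorem 2}

The proof is divided into five lemmas. The first three bound $M(t)$,
the fourth compares $\delta$ with $k$, and the fifth gives the second
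term of $b(n)$.

\medskip
{\bf Lemma 1} {\it For each $\sigma\in{\rm Aut}(\C)$ and $x\in\B$, there
is a Hermitian norm on $\C^N$ in which $\sigma(R_v)$ has operator norm
at most $t_v(x)$ for all $v\in{\cal C}$.}

\medskip
{\it Proof of Lemma 1}. We first show that the variation in Proposition
2 has only two Hodge degrees, which are consecutive. Apply Proposition 3
at a cusp of $\Gamma'$, with the coordinates rescaled for $\Gamma'$.
Then $R$ has rank one. The group $H=\sigma(\Gamma'_v)$ commutes with
$R$, acts trivially on the three graded pieces, and has this property:
\begin{quote}
$(*)$ the only $H$-invariant subspace not contained in $\ker R$ is $\C^N$.
\end{quote}
For $\sigma={\rm id}$ this holds because such a subspace contains $v$
and $\Lambda_v$ spans $v^\perp/\C v$. The property is preserved by
$\sigma$. It also holds for the dual representation, since the dual of
the standard one is its complex conjugate.

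The variation on $U=\ker R/\im R$ descends to a compact torus and has
trivial monodromy. By the theorem of the fixed part [21, Section 7], its
filtration $F^\bullet U$ is constant. Let $p$ be the Hodge degree of the
line $\C^N/\ker R$, so that $\im R$ has degree $p-1$. Let
$S\subset\ker R$ be the preimage of $F^{p-1}U$. Then $F^p_\zeta$ and
$F^{p-1}_\zeta$ have the same image in $\C^N/S$, and this image is a
line. Griffiths transversality passes to the limit, so derivatives of
sections of $F^p_\zeta$ lie in $F^{p-1}_\zeta$. Hence
$S'=S+F^p_\zeta$ is independent of $\zeta$.

If $\gamma\in\Gamma_v'$ acts by
$(\zeta,z)\mapsto(\zeta+\tau,z+a(\zeta))$, then
$\sigma(\gamma)F^p_\zeta=e^{a(\zeta)R}F^p_{\zeta+\tau}$. Since $S$ is
$H$-invariant and contains $\im R$, the space $S'$ is $H$-invariant. By
$(*)$, $S'=\C^N$ and $S=\ker R$. Thus all Hodge degrees are at least
$p-1$. For the dual variation the top graded piece has degree $1-p$, so
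the same argument shows that its Hodge degrees are at least $-p$.
Therefore only the degrees $p-1$ and $p$ occur.

The period map is then a holomorphic map from $\B$ to a domain of
matrices $\{Z:\|Z\|<1\}$, where $\|Z\|$ is the operator norm. We may
assume that it sends $x$ to $0$. If $\|Z\|=\tanh\theta$, the Hodge norms
at $Z$ and at $0$ differ by a factor at most $e^\theta$, as one sees
from the singular value decomposition of $Z$. By the Schwarz lemma, the
image $Z$ of $x'$ satisfies $\|Z\|\leq\tanh(d(x,x')/2)$. Consequently,
in the Hodge norm at $x$,
$$\|\sigma(\gamma)\|\leq e^{d(x,\gamma x)/2}\qquad(\gamma\in\Gamma').$$
Take $\gamma=T_v^m=1+mR_v\in\Gamma'$. If $R$ is nilpotent of rank one
and $\|1+R\|=e^\theta$, then $\|R\|=2\sinh\theta$. So the lemma follows
from (1). $\Box$

\medskip
{\bf Lemma 2} {\it Let $v_1,\ldots,v_M\in{\cal C}$ satisfy
$t_{v_i}(x)\leq t$ for some $x\in\B$. Let $g(\ell)$ be the rank of the
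matrix with entries $\la v_i,v_j\ra^\ell$, so that $g(0)=1$. Then for
all $\ell\geq0$,
$$g(\ell)\leq4^\ell\exp(3\sqrt{Nt}).$$}

{\it Proof of Lemma 2}. It suffices to treat an $\ell$ which maximizes
$4^{-\ell}g(\ell)$, and we may assume $\ell\geq1$. Put $r=g(\ell)$. Then
\begin{equation}
g(\ell-h)\leq4^{-h}r\qquad(0\leq h\leq\ell).
\end{equation}
Also $4^\ell\leq r\leq\binom{n+\ell}{\ell}\leq2^{n+\ell}$, so
$\ell\leq n$.

Work in the basis of Proposition 2. Every ideal becomes principal in a
finite extension, so after enlarging $K$ we can write
$R_{v_i}=u_i\varphi_i$ with a column $u_i$ and a row $\varphi_i$ over
${\cal O}_K$. Put $c_{ij}=\varphi_j u_i\in{\cal O}_K$. For suitable
$\alpha_i\in\C^*$ we have
$c_{ij}=\sqrt{-1}\,\alpha_i\alpha_j^{-1}\la v_i,v_j\ra$. A Hermitian
matrix of rank $r$ has a non-zero principal minor of size $r$. Hence so
does $(c_{ij}^\ell)$. Call this minor $\Delta$ and its index set $I$.

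For any $\sigma$, the number $\sigma(\Delta)$ is the pairing of
$\bigwedge_{i\in I}\sigma(\varphi_i)^{\otimes\ell}$ with
$\bigwedge_{i\in I}\sigma(u_i)^{\otimes\ell}$. By Hadamard's inequality
and Lemma 1,
\begin{equation}
|\sigma(\Delta)|\leq\prod_{i\in I}
\big(\|\sigma(\varphi_i)\|\,\|\sigma(u_i)\|\big)^\ell\leq t^{\ell r}.
\end{equation}

Next we show that $\Delta$ is highly divisible. Let $p\leq\ell$ be a
prime and $m=\lfloor\ell/p\rfloor$. In this paragraph, products and
powers of matrices are entrywise. With $c=(c_{ij})$, we have
$c^p=f+pf'$, where $f'$ is integral and
$f_{ij}=\sum_\nu\varphi_{j\nu}^pu_{i\nu}^p$. The matrix $f$ has rank at
most $N$. Expand
$$c^\ell=c^{\ell-mp}\sum_{h=0}^m\binom mh f^h(pf')^{m-h}$$
and fix $1\leq j\leq m$. The terms with $h<j$ are divisible by
$p^{m-j+1}$. Substituting $pf'=c^p-f$ turns the sum of the other terms
into an integral combination of the matrices $f^hc^{\ell-hp}$ with
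$j\leq h\leq m$. By (3), its rank $r_j$ satisfies
$$\frac{r_j}{r}\leq\sum_{h\geq j}\binom{n+h}{h}4^{-hp}\leq2^{-jp}A,
\qquad A:=(1-2^{-p})^{-N}.$$
So, locally at any prime of $K$ over $p$, at least $r-r_j$ of the
elementary divisors of $(c_{ii'}^\ell)_{i,i'\in I}$ are divisible by
$p^{m-j+1}$. Summing over $j$, we find that $p^{e_p}$ divides $\Delta$,
where $e_p=\sum_{j=1}^m\max(0,r-r_j)$.

Comparison with an integral gives
$\sum_{j\geq1}\min(1,2^{-jp}A)\leq(1+\log A)/(p\log2)$, and
$\log A\leq N/(2^p-1)$. With $a=N/(\ell\log2)\geq1$, it follows that
$$\frac{e_p}{r}\geq\Big\lfloor\frac\ell p\Big\rfloor-\frac1{p\log2}
-\frac\ell p\min\Big(1,\frac a{2^p-1}\Big).$$
Some conjugate of $\Delta$ has absolute value at least $\prod p^{e_p}$.
Now $\sum_{p\leq\ell}(\log p)/p\leq\log\ell$ by [19], and
$$\sum_p\Big\lfloor\frac\ell p\Big\rfloor\log p\geq
\log\ell!-\ell\sum_p\frac{\log p}{p(p-1)}\geq\log\ell!-0.756\,\ell.$$
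By Stirling's formula,
$\log\ell!-(\log\ell)/\log2\geq\ell\log\ell-1.14\,\ell$. Thus (4) yields
\begin{equation}
\log t\geq\log\ell-1.896-\Phi(a),\qquad
\Phi(a):=\sum_p\frac{\log p}{p}\min\Big(1,\frac a{2^p-1}\Big).
\end{equation}

We claim that $\Phi(a)\leq\frac13+\frac14\log a$ for $a\geq1$. As $\Phi$
is piecewise linear and the right side is concave, it suffices to check
$a=1$ and $a=2^p-1$. For $p\geq17$, use $\Phi(2^p-1)\leq\log p+\frac18$.
The remaining cases are these:
$$\begin{array}{c|ccccccc}
a&1&3&7&31&127&2047&8191\\ \hline
\Phi(a)<&0.19&0.55&0.81&1.11&1.34&1.6&1.8
\end{array}$$
With $\kappa=\ell/N\leq1$, (5) now gives $\kappa^{5/4}\leq11t/N$.
Finally, put $y=e(1+\kappa)/(4\kappa)$. Since
$r\leq(e(N+\ell)/\ell)^\ell$,
$$\log(4^{-\ell}r)\leq N\kappa\log y\leq0.9\,N\kappa^{5/8}
\leq0.9\sqrt{11Nt}\leq3\sqrt{Nt}.$$
The second inequality follows from $\log y\leq\frac8{3e}y^{3/8}$ when
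$\kappa\leq\frac16$, and from $\log y\leq y/e$ when
$\frac16\leq\kappa\leq1$. $\Box$

\medskip
{\bf Lemma 3} {\it If $n\geq2000$, then $M(t)\leq\exp(28\sqrt{Nt})$ for
all $t>0$.}

\medskip
{\it Proof of Lemma 3}. Suppose that $M(t)\exp(-28\sqrt{Nt})$ exceeds
$1$ at some $t_0$. Choose $t\leq t_0$ at which this function exceeds
both $1$ and half of its supremum on $(0,t_0]$. Then $M:=M(t)\geq2$, so
$t\geq2$ and $s:=14\sqrt{Nt}\geq885$. Choose $x$ and distinct
$v_1,\ldots,v_M$ with $t_{v_i}(x)\leq t$. For every $x'\in\B$ and $y>0$,
\begin{equation}
\#\{j:t_{v_j}(x')\leq yt\}\leq2Me^{-s(1-y)}.
\end{equation}
This is trivial for $y\geq1$. For $y<1$ it follows from the choice of
$t$, because $2(1-\sqrt y)\geq1-y$.

Use the notation of (2) and put $\ell=\lfloor s/4\rfloor$. Divide the
closed unit disc into at most $9s^2$ cells of diameter at most $1/s$.
Fix $i$ and a cell containing some of the numbers $z_{ji}$. Let $z_*$ be
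one of these with largest modulus, and put
$$w=(1-1/s)z_*,\qquad x'=(1,w\xi_i)/\sqrt{1-|w|^2}.$$
If $z=z_{ji}$ lies in the cell, then $|z-w|\leq2/s$, while
$1-|w|^2\geq1/s$. Hence
$$\frac{t_{v_j}(x')}{t_{v_j}(x)}=\frac{|1-\bar wz|^2}{1-|w|^2}
=1-|z|^2+\frac{|z-w|^2}{1-|w|^2}\leq1-|z_*|^2+\frac6s.$$
By (6), the cell contributes to $\sum_j|z_{ji}|^{2\ell}$ at most
$$2e^6M|z_*|^{2\ell}e^{-s|z_*|^2}\leq2e^6M\Big(\frac{\ell}{es}\Big)^\ell
\leq2e^6M(4e)^{-\ell}.$$
Therefore $\sum_{i,j}|z_{ij}|^{2\ell}\leq18e^6s^2M^2(4e)^{-\ell}$.

The Hermitian matrix $(z_{ij}^\ell)$ has trace $M$. If $\rho$ is its
rank, the Cauchy--Schwarz inequality for its eigenvalues gives
$M^2\leq\rho\sum_{i,j}|z_{ij}|^{2\ell}$. On the other hand, expanding
$z^\ell$ in powers of $z-1$ and using (2) and Lemma 2, we get
$$\rho\leq g(0)+\cdots+g(\ell)\leq\frac43\,4^\ell e^{3s/14}.$$
Together these give $e^\ell\leq24e^6s^2e^{3s/14}$, and so
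$e^{s/28}\leq24e^7s^2$. This is false for $s\geq885$. $\Box$

\medskip
{\bf Lemma 4} {\it For each $v\in{\cal C}$ we have
$|G_v|\leq400^nd_v$. Consequently $\delta\geq400^{-n}k$.}

\medskip
{\it Proof of Lemma 4}. We omit the subscript $v$ and put $m=n-1$, so
that $G\subset{\rm GL}_{2m}(\Z)$. We use Minkowski's bound and the
accompanying Sylow theorem [23, Section 1]. The $2$-part of $|G|$ is at
most $16^m$. For odd $p$, a Sylow $p$-subgroup of $G$ embeds in
$(\Z/p)^a\rtimes S_a$, where $a=\lfloor2m/(p-1)\rfloor$. So it is
trivial if $p>2m+1$, and it always has an elementary abelian subgroup
$Q$ of index at most $p^{2m/(p-1)^2}$. Writing $d_{(p)}$ for the
$p$-part of $d$, we claim that
\begin{equation}
|Q|\leq p\,d_{(p)}.
\end{equation}

Let $W=H^0(A,L)$, and let $K(L)$ be the group of the $d^2$ translations
which preserve $L$. Lifts of these translations to $L$ act on $W$ and
form a basis of $\End W$; see [16, Section 1]. Write
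$K(L)=K_p\oplus K'$, where $K_p$ is the $p$-part. Lifts from different
summands commute. Hence $W=W_p\otimes W'$, with $\dim W_p=d_{(p)}$, and
the lifts of $K_p$ and $K'$ span $\End W_p$ and $\End W'$ respectively.
An automorphism $g$ of $(A,L)$ normalizes both algebras, so it acts as
$g_p\otimes g'$. A projective representation of a $p$-group of dimension
prime to $p$ can be made linear. So we may assume that $Q$ acts linearly
on $W'$, and then also on $W_p$. Since $Q$ is abelian,
$\dim(\End W_p)^Q\geq d_{(p)}$.

Consider the involutions $y\mapsto y_0-y$ of $A$ which preserve $L$.
Since $L$ is ample they exist, and $K(L)$ acts simply transitively on
them by composition. The group $Q$ permutes them by conjugation. The
number of $K_p$-orbits is prime to $p$, so one such orbit ${\cal I}$ is
$Q$-invariant. Let $J_p\otimes J'$ be a lift of one element of
${\cal I}$. Lifts of the $d_{(p)}^2$ elements of ${\cal I}$ form a basis
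of the space $(\End W_p)\otimes J'$, and $Q$ permutes them up to
scalars. In particular $Q$ acts on $J'$ by a character $\chi$, and the
$\chi$-eigenspace of this space has dimension at least $d_{(p)}$. Each
$Q$-orbit in ${\cal I}$ contributes at most one to that dimension. Thus
there are at least $d_{(p)}$ orbits.

The stabilizer in $Q$ of an involution permutes its $4^m$ fixed points.
As $p$ is odd, it fixes one of them. It is therefore cyclic, of order at
most $p$. Each orbit thus has at least $|Q|/p$ elements, and
$d_{(p)}|Q|/p\leq d_{(p)}^2$. This proves (7).

Now multiply over all primes. Since $\sum_{p\leq y}\log p<1.02\,y$ by
[19] and $\sum_{p\geq3}(\log p)/(p-1)^2<0.55$, we obtain
$|G|\leq16^me^{1.02(2m+1)}e^{1.1m}d\leq400^nd$. $\Box$

\medskip
{\bf Lemma 5} {\it $\Vol(X)\geq4^{n-1}\delta/(n^2\log n)$.}

\medskip
{\it Proof of Lemma 5}. Put $r=1-1/n$ and $\beta=2(1+r)$. Fix $x$, let
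$v_1,\ldots,v_M$ be all the vectors with $t_v(x)<\beta$, and put
$y_i=\log(\beta/t_i)$. For $|z|\leq1$ we have
$|1-rz|\geq\frac{1+r}2|1-z|$. So (2) gives
$\log|1-rz_{ij}|\geq(y_i+y_j)/2$ for $i\neq j$. Since the matrices
$(z_{ij}^\ell)$ are positive semi-definite,
$$(M-1)\sum_iy_i-M\log n\leq\sum_{i,j}\log|1-rz_{ij}|
=-\sum_{\ell\geq1}\frac{r^\ell}{\ell}\sum_{i,j}z_{ij}^\ell\leq0.$$
Hence $\sum y_i\leq2\log n$ if $M\geq2$. Put
$f(t)=\min(\log^+(\beta/t),2\log n)$. Then
$\sum_vf(t_v(x))\leq2\log n$ in every case, and Proposition 1 gives
$$2\log n\cdot\Vol(X)\geq\frac{\beta^n(1-n^{-2n})}{n^2}\,\delta
\geq\frac{4^n}{2n^2}\,\delta.\qquad\Box$$

\medskip
{\it Proof of Theorem 2}. By Proposition 1,
$$M(t)\Vol(X)\geq\delta\,t^n/n\qquad(t>0).$$
If $n<2000$, let $t$ increase to $2$. We get
$\Vol(X)/\delta\geq2^n/n\geq(n/1500)^n$. If $n\geq2000$, take
$t=n^2/(196N)$. Then $M(t)\leq e^{2n}$ by Lemma 3, and
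$$\frac{\Vol(X)}{\delta}\geq\frac1n\Big(\frac{n^2}{196e^2N}\Big)^n
\geq\frac1n\Big(\frac n{1449}\Big)^n\geq\Big(\frac n{1500}\Big)^n.$$
Together with Lemma 5, this shows that $\Vol(X)\geq b(n)\,\delta$. We
have $\delta\geq400^{-n}k$ by Lemma 4, and $\delta\geq k$ when $X$ is
torsion-free at infinity. $\Box$

\section{Proof of Theorem 3}

The examples are Picard modular varieties. We estimate their volumes by
counting null vectors, using the following form of the classical formula
for the residue of an Eisenstein series.

\medskip
{\bf Lemma 6} {\it For any $X$ and any $x\in\B$,
$$f(x):=\liminf_{s\downarrow n}\ (s-n)\sum_{v\in{\cal C}}t_v(x)^{-s}
\leq\frac{\delta}{\Vol(X)}.$$}

{\it Proof of Lemma 6}. At most one term has $t_v(x)<2$, and omitting it
does not change $f$. So Proposition 1 and Fatou's lemma give
$\int_Xf\leq\delta$. Since $f(x')\leq e^{n\,d(x,x')}f(x)$, the function
$f$ is finite and continuous. The mean of $t_v^{-s}$ over the sphere of
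radius $r$ about $x$ is $t_v(x)^{-s}$ times a factor depending only on
$r$ and $s$. This factor tends to $1$ as $s\to n$, because the Poisson
kernel $t_v^{-n}$ is harmonic. By Fatou's lemma again, $f$ is
superharmonic. A non-negative superharmonic function on a complete
manifold of finite volume is constant [5]. $\Box$

\medskip
{\it Proof of Theorem 3}. Let ${\cal O}=\Z[\sqrt{-1}]$, and let $\Gamma$
consist of the matrices in ${\rm U}(n,1;{\cal O})$ congruent to $1$
modulo $3$. This group is torsion-free and injects into ${\rm PU}(n,1)$.
Its parabolic fixed points are given by the primitive null vectors
$w\in{\cal O}^N$. The stabilizer of such a point acts on ${\cal O}w$,
and on the positive definite unimodular lattice
$\Lambda=({\cal O}^N\cap w^\perp)/{\cal O}w$, by elements of finite
order congruent to $1$ modulo $3$. So it acts trivially on both, and the
cusps are unipotent. The normalized vector is $v=\sqrt3\,w$.

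For $\tau\in3(1+\sqrt{-1})({\cal O}^N\cap w^\perp)$, the Heisenberg
translation
$$y\mapsto y+\la y,w\ra\tau-\la y,\tau\ra w-\tfrac12\la\tau,\tau\ra\la y,w\ra w$$
belongs to $\Gamma$. The commutator of two of these is $T_v^h$ with
$h=\pm\frac23{\rm Im}\la\tau,\tau'\ra$. On $3(1+\sqrt{-1})\Lambda$ this
form is $12$ times a unimodular one. Hence $d_v\leq12^{n-1}$ and
$\delta\leq12^{n-1}k$.

At $x=(1,0,\ldots,0)$ we have $t_v(x)=6|w_0|^2$. Let $a\in{\cal O}$ have
coprime real and imaginary parts, with $r\leq|a|\leq2r$, and let
$y\in{\cal O}^{n-1}$ with $|y|\leq r$. The solutions $a'\in{\cal O}$ of
${\rm Re}(a\bar a')=|y|^2$ are spaced $|a|$ apart on a line at distance
at most $r$ from $0$. So one of them has $|a'|\leq2r$. Then
$w=(a+a',a-a',2y)$ is a null vector with $6|w_0|^2\leq96r^2$. Counting
the pairs $(a,y)$, we see that as $t\to\infty$ the number of null
vectors in ${\cal O}^N$ with $6|w_0|^2\leq t$ is at least
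$$\Big(\frac{18}{\pi^2}+o(1)\Big)\frac{(\pi t/96)^n}{(n-1)!}.$$
The sum of $(6|w_0|^2)^{-s}$ over all non-zero null vectors equals
$\sum_vt_v(x)^{-s}$ times
$\sum_{0\neq\lambda\in{\cal O}}|\lambda|^{-2s}$, and the last sum is less
than $7$ for $s\geq2$. By partial summation and Lemma 6,
$$\frac{\delta}{\Vol(X)}\geq\frac{n\,(\pi/96)^n}{4\,(n-1)!}.$$
Since $n!\leq e\sqrt n\,(n/e)^n$, we conclude that
$$\frac{\Vol(X)}k\leq\frac{n!}{3n^2}\Big(\frac{1152}\pi\Big)^n
\leq(135\,n)^n.\qquad\Box$$

\bigskip
{\bf References}

\medskip
[1] U. Bader, D. Fisher, N. Miller and M. Stover, Arithmeticity,
superrigidity and totally geodesic submanifolds of complex hyperbolic
manifolds, {\it Invent. math.} {\bf 233} (2023), 169-222

[2] B. Bakker and J. Tsimerman, The Kodaira dimension of complex
hyperbolic manifolds with cusps, {\it Compositio Math.} {\bf 154}
(2018), 549-564

[3] G. Baldi and E. Ullmo, Special subvarieties of non-arithmetic ball
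quotients and Hodge theory, {\it Annals of Math.} {\bf 197} (2023),
159-220

[4] H. F. Blichfeldt, The minimum value of quadratic forms, and the
closest packing of spheres, {\it Math. Ann.} {\bf 101} (1929), 605-608

[5] S. Y. Cheng and S.-T. Yau, Differential equations on Riemannian
manifolds and their geometric applications, {\it Comm. Pure Appl. Math.}
{\bf 28} (1975), 333-354

[6] Y. Deng, On the nilpotent orbit theorem of complex variations of
Hodge structure, arXiv:2203.04266

[7] G. Di Cerbo and L. F. Di Cerbo, A sharp cusp count for complex
hyperbolic surfaces and related results, {\it Arch. Math.} {\bf 103}
(2014), 75-84

[8] G. Di Cerbo and L. F. Di Cerbo, On the canonical divisor of smooth
toroidal compactifications of complex hyperbolic manifolds, {\it Math.
Res. Lett.} {\bf 24} (2017), 1005-1022

[9] H. Esnault and M. Groechenig, Cohomologically rigid local systems
and integrality, {\it Selecta Math.} {\bf 24} (2018), 4279-4292

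[10] H. Garland and M. S. Raghunathan, Fundamental domains for lattices
in (R-)rank 1 semisimple Lie groups, {\it Annals of Math.} {\bf 92}
(1970), 279-326

[11] S. Hersonsky and F. Paulin, On the volumes of complex hyperbolic
manifolds, {\it Duke Math. J.} {\bf 84} (1996), 719-737

[12] J.-M. Hwang, On the volumes of complex hyperbolic manifolds with
cusps, {\it Internat. J. Math.} {\bf 15} (2004), 567-572

[13] A. Kappes and M. M\"oller, Lyapunov spectrum of ball quotients with
an application to commensurability questions, {\it Duke Math. J.}
{\bf 165} (2016), 1-66

[14] T. Mochizuki, {\it Kobayashi-Hitchin correspondence for tame
harmonic bundles and an application,} Ast\'erisque {\bf 309}, 2006

[15] N. Mok, Projective algebraicity of minimal compactifications of
complex-hyperbolic space forms of finite volume, in {\it Perspectives in
analysis, geometry, and topology,} Birkh\"auser, 2012, 331-354

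[16] D. Mumford, On the equations defining abelian varieties I,
{\it Invent. math.} {\bf 1} (1966), 287-354

[17] J. R. Parker, On the volumes of cusped, complex hyperbolic
manifolds and orbifolds, {\it Duke Math. J.} {\bf 94} (1998), 433-464

[18] O. Regev and N. Stephens-Davidowitz, A simple proof of a reverse
Minkowski theorem for integral lattices, arXiv:2306.03697

[19] J. B. Rosser and L. Schoenfeld, Approximate formulas for some
functions of prime numbers, {\it Illinois J. Math.} {\bf 6} (1962),
64-94

[20] C. Sabbah and C. Schnell, Degenerating complex variations of Hodge
structure in dimension one, arXiv:2206.08166

[21] W. Schmid, Variation of Hodge structure: the singularities of the
period mapping, {\it Invent. math.} {\bf 22} (1973), 211-319

[22] P. Schmutz Schaller and J. Wolfart, Semi-arithmetic Fuchsian groups
and modular embeddings, {\it J. London Math. Soc.} {\bf 61} (2000),
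13-24

[23] J.-P. Serre, Bounds for the orders of the finite subgroups of
$G(k)$, in {\it Group representation theory,} EPFL Press, 2007, 405-450

[24] C. Simpson, Higgs bundles and local systems, {\it Publ. Math. IHES}
{\bf 75} (1992), 5-95

[25] L. R. Welch, Lower bounds on the maximum cross correlation of
signals, {\it IEEE Trans. Inform. Theory} {\bf 20} (1974), 397-399

\end{document}
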